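\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\HH{\mathbb{H}}
\def\Ric{\mathrm{Ric}}
\def\la{\langle}
\def\ra{\rangle}
\def\p{\partial}
\def\e{\varepsilon}
\def\a{\alpha}
\def\b{\beta}

\begin{document}

\title[Well-posedness of the spacelike mean curvature flow]
{A local maximum principle and well-posedness of the spacelike mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the spacelike mean curvature flow in $\R^{n,m}$ is well posed in the class of complete solutions, in every dimension and codimension. Every $1$-Lipschitz map $\R^n\to\R^m$ whose graph contains no null line is the initial value of exactly one flow which is complete at positive times, and every complete flow arises in this way. No assumption is made on curvature or on the behaviour at infinity. The starting point is the local maximum principle of Lee and Tam for the Ricci flow, which we carry over to spacelike flows. As applications, we classify complete self-expanders, and we show that the flow in pseudo-hyperbolic space converges to a maximal submanifold from arbitrary entire initial data without null lines.
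\end{abstract}

\maketitle

\section{Introduction}\label{s-intro}

Let $\R^{n,m}$, $n,m\ge1$, be the space $\R^n\times\R^m$ with the bilinear form
\[
\la (x,y),(x',y')\ra=x\cdot x'-y\cdot y'.
\]
We write $Q(X)=\la X,X\ra$, and we reserve $|\cdot|$ for Euclidean norms. A smooth map $u:\R^n\to\R^m$ is {\it spacelike} if the induced metric $g_{ij}=\delta_{ij}-u_i\cdot u_j$ on its graph is positive definite. The graphs $M_t$ of spacelike maps $u(\cdot,t)$ move by mean curvature if
\begin{equation}\label{e-flow}
\p_tu=g^{ij}u_{ij}.
\end{equation}
By a {\it flow} we mean a smooth spacelike solution of \eqref{e-flow} on $\R^n\times(0,T)$. It is {\it complete} if $g(t)$ is complete for every $t\in(0,T)$.

Nothing is lost by considering graphs. The projection to $\R^n$ of a connected, complete, spacelike immersed $n$-manifold is a local diffeomorphism which does not decrease lengths. It is therefore a covering map, and hence a diffeomorphism.

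The spacelike flow is used to construct slices of prescribed mean curvature in general relativity \cite{EH}, and in $\R^{3,3}$ it is a reduction of the $G_2$-Laplacian flow \cite{LL}. Ecker \cite{E97} proved that every smooth spacelike $u_0:\R^n\to\R$ is the initial value of a solution for all time, and he studied nearly null data in \cite{E03}. Lambert and Lotay \cite{LL} extended the existence theorem to every codimension.

Uniqueness, however, fails. The translating solution $\log\cosh x_1+t$ is not the solution which these constructions produce from $\log\cosh x_1$. This leaves the problem of finding a class in which the flow both exists and is unique, without restricting the initial data at infinity. We show that complete flows form such a class, and we determine their initial values exactly.

A {\it null line} is an affine line with direction $N\ne0$, $Q(N)=0$. We call $u_0:\R^n\to\R^m$ {\it admissible} if it is $1$-Lipschitz and its graph $M_0$ contains no null line. Null segments and null rays are allowed, and $M_0$ may be a light cone. Let $A$ and $H$ be the second fundamental form and the mean curvature vector. The normal bundle is negative definite, and $\|\cdot\|$ denotes the norms defined by $g$ and by $-\la\cdot,\cdot\ra$ on this bundle.

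\begin{thm}\label{t-main}
Let $n,m\ge1$.
\begin{enumerate}
\item[(i)] If $u$ is a complete flow on $(0,T)$, then $u(\cdot,t)$ converges uniformly as $t\to0$ to an admissible map $u_0$, called its initial value. For $0\le s<t<T$,
\begin{equation}\label{e-est}
\|H\|^2\le\frac n{2t},\quad \|A\|^2\le \frac m{2t},\quad |u(\cdot,t)-u(\cdot,s)|\le\sqrt{2n(t-s)}.
\end{equation}
\item[(ii)] Every admissible $u_0$ is the initial value of a complete flow $u$ on $(0,\infty)$. Any complete flow on $(0,T)$ with initial value $u_0$ is a restriction of $u$.
\item[(iii)] If admissible maps $u_0^j$ converge locally uniformly to an admissible map $u_0$, then the corresponding flows converge locally uniformly on $\R^n\times[0,\infty)$ and in $C^\infty_{\rm loc}(\R^n\times(0,\infty))$.
\item[(iv)] If $u_0$ is smooth and spacelike on an open set $U$, then $u$ is smooth on $U\times[0,\infty)$.
\end{enumerate}
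\end{thm}

Bounds of the form \eqref{e-est} were known for the particular solutions constructed in \cite{E97,LL}. Here they follow from completeness alone. To our knowledge, the uniqueness in (ii) is new for every $n\ge2$, even when $m=1$ and $u_0$ is smooth.

The model for Theorem \ref{t-main} is the Ricci flow on surfaces. There, instantaneously complete solutions exist and are unique by the work of Giesen and Topping \cite{GT} and Topping \cite{T}, and the initial data may be a measure by the work of Topping and Yin \cite{TY}. When $n=m=1$, this is more than an analogy. In null coordinates, the slope $w$ of a solution of \eqref{e-flow} satisfies $w_t=(\log w)_{\xi\xi}$, which is the Ricci flow of the metrics $w(d\xi^2+dy^2)$. Theorem \ref{t-main} extends this translation invariant case to all $n$ and $m$.

For comparison, the uniqueness theorems \cite{CY,LM,DS} for noncompact mean curvature flow in Riemannian spaces require conditions on the curvature, the symmetry or the dimension. For entire spacelike curves with bounded slopes in $\R^{2,k}$, see \cite{VZ}.

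\begin{rem}
Completeness cannot be replaced by a condition on the initial data. Through the reduction above, the solutions of Rodr\'iguez and V\'azquez \cite{RV} give non-static flows starting from a straight line in $\R^{1,1}$.
\end{rem}

When $m>1$ there is no ordering of graphs. Uniqueness will follow instead from the following comparison principle.

\begin{thm}\label{t-comparison}
Let $M_t$ and $M_t'$ be complete flows on $(0,T)$ with initial values $M_0$ and $M_0'$. Then for all $t\in(0,T)$,
\[
\inf_{X\in M_t,\,X'\in M_t'}Q(X-X')\ \ge\ \inf_{X\in M_0,\,X'\in M_0'}Q(X-X').
\]
\end{thm}

Since Theorem \ref{t-main} allows rough and null initial data, it applies to cones. A {\it self-expander} is a flow on $(0,\infty)$ with $M_t=\sqrt t\,M_1$. An {\it admissible cone} is the graph of a positively $1$-homogeneous admissible map. If $\lambda^{-1}u_0(\lambda x)$ converges for every $x$ as $\lambda\to\infty$, the graph of the limit is the {\it asymptotic cone} of $M_0$.

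\begin{cor}\label{c-expander}
Taking the initial value is a bijection from complete self-expanders onto admissible cones. If an admissible $M_0$ has an admissible asymptotic cone $\mathcal C$, then $t^{-1/2}M_t$ converges locally smoothly, as $t\to\infty$, to the time one slice of the self-expander coming out of $\mathcal C$.
\end{cor}

Convergence to self-expanders for data asymptotic to strictly spacelike cones was obtained in \cite{LL}. At the other extreme are the cones contained in $\{Q=0\}$. These correspond to the pseudo-hyperbolic space $\HH^{n,m-1}=\{Q=-1\}$.

\begin{cor}\label{c-hyperbolic}
Let $m\ge2$.
\begin{enumerate}
\item[(a)] Every admissible cone in $\{Q=0\}$ is the asymptotic cone of exactly one connected, complete, maximal spacelike $n$-submanifold of $\HH^{n,m-1}$.
\item[(b)] Let $M_0\subset\HH^{n,m-1}$ be the graph of an admissible map. There is exactly one mean curvature flow $\Sigma_\tau$, $\tau>0$, in $\HH^{n,m-1}$ by complete entire spacelike graphs which converges to $M_0$ as $\tau\to0$. The asymptotic cone of $M_0$ exists and is admissible, and as $\tau\to\infty$, $\Sigma_\tau$ converges locally smoothly to the maximal submanifold with this asymptotic cone.
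\end{enumerate}
\end{cor}

Part (a) is not new. It is the solution of the asymptotic Plateau problem by Seppi, Smith and Toulisse \cite{SST}, which followed \cite{BS,LTW}. We obtain it here as the self-similar null case of Theorem \ref{t-main}.

Our method comes from the Ricci flow. Lee and Tam \cite[Theorem 1.1, Corollary 3.2]{LT} multiplied a subsolution by a high power of a cutoff function built from Perelman's distance estimate \cite{P}. They showed in this way that a subsolution which is nonpositive initially on a ball is bounded at the centre by any power of $t$. As in Chen's work \cite{Chen}, no curvature bound is needed for the cutoff if the flow is complete. Their principle is an ingredient of Lee's uniqueness theorem for Ricci flows with curvature $O(t^{-1})$ \cite{Lee}.

A spacelike flow is a supersolution of the Ricci flow, so the same cutoff is available. It gives the $O(t^{-1})$ curvature bound automatically. By keeping track of the constant in front of the power of $t$, we can also treat subsolutions of exponential growth, which is the growth of the position vector.

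Two further ideas are borrowed. The use of $Q(X-Y)$ as an exhaustion function goes back to Cheng and Yau \cite{ChengYau}. The two-point function of Theorem \ref{t-comparison}, and compactness in the absence of null lines, have elliptic counterparts in \cite{BS,CTT,LTW,SST}.

The paper is organized as follows. Section \ref{s-lemmas} contains lemmas on distance, tilt and null lines. In Section \ref{s-MP} we prove the local maximum principle and Theorem \ref{t-main}(i). In Section \ref{s-comparison} we prove Theorem \ref{t-comparison}. In Section \ref{s-existence} we finish the proof of Theorem \ref{t-main} and derive the corollaries.

\section{Distance, tilt and null line Lemmas}\label{s-lemmas}

Let $u$ be a flow. Put $X(x,t)=(x,u(x,t))$ and $V=g^{ij}\Gamma_{ij}^k\p_k$. Equation \eqref{e-flow} says that $\p_tX=g^{ij}X_{ij}=H+dX(V)$. We use the operator
\[
\Box=\p_t-g^{ij}\p_i\p_j=\p_t-V-\Delta_{g(t)}.
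\]
Locally, the flow of $-V$ gives a parametrization in which $\p_tX=H$ and $\Box=\p_t-\Delta$.

\begin{lma}\label{l-evolution}
Along a flow, for every fixed $Y\in\R^{n,m}$,
\begin{gather}
\p_tg-\mathcal L_Vg+2\Ric\ge0,\label{e-super}\\
\Box\|H\|^2\le-\frac2n\|H\|^4,\qquad \Box\|A\|^2\le-\frac2m\|A\|^4,\label{e-HA}\\
\Box\, Q(X-Y)=-2n.\label{e-Q}
\end{gather}
\end{lma}

\begin{proof}
Write $A=\sum h^\a\nu_\a$ and $H=\sum H^\a\nu_\a$, where $\la\nu_\a,\nu_\b\ra=-\delta_{\a\b}$. Then $\p_tg-\mathcal L_Vg=2\sum H^\a h^\a$. The Gauss equation gives $\Ric=\sum\big((h^\a)^2-H^\a h^\a\big)$, and \eqref{e-super} follows.

The standard evolution equations (see \cite{LL}) are
\begin{align*}
\Box\|H\|^2&=-2\|\nabla H\|^2-2\Big\|\sum_\a H^\a h^\a\Big\|^2,\\
\Box\|A\|^2&=-2\|\nabla A\|^2-2\sum_{\a,\b}\big(\mathrm{tr}\,h^\a h^\b\big)^2-2\sum_{\a,\b}\|[h^\a,h^\b]\|^2 .
\end{align*}
The $n\times n$ matrix $\sum H^\a h^\a$ has trace $\|H\|^2$, and the $m\times m$ matrix $(\mathrm{tr}\,h^\a h^\b)$ has trace $\|A\|^2$. So \eqref{e-HA} follows from the Cauchy--Schwarz inequality.

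Finally, $\Box X=0$, so $\Box\,Q(X-Y)=-2g^{ij}\la X_i,X_j\ra=-2n$.
\end{proof}

The next lemma is a version of \cite[Lemma 8.3]{P}. We give the proof because we have only the inequality \eqref{e-super}, and because we do not assume that $V$ generates a global flow.

\begin{lma}\label{l-distance}
Let $u$ be a complete flow, let $[t_1,t_2]\subset(0,T)$, and put $d(x,t)=d_{g(t)}(0,x)$. There is a continuous function $\psi\ge d$ on $\R^n\times[t_1,t_2]$, with compact sublevel sets, which has the following property. Near each point $(x_0,t_0)$ there is a smooth function $\bar\psi\ge\psi$ such that, at $(x_0,t_0)$,
\[
\bar\psi=\psi,\qquad \|\nabla\bar\psi\|\le1,\qquad \Box\bar\psi\ge0.
\]
\end{lma}

\begin{proof}
Fix $t_0$ and $R$. The closed $g(t_0)$-ball of radius $2R+1$ about $0$ is compact. For $t$ near $t_0$, the metrics $g(t)$ are close to $g(t_0)$ on this ball, so it contains the $g(t)$-ball of radius $R$. It follows that $d$ is continuous and that its sublevel sets in $\R^n\times[t_1,t_2]$ are compact.

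Suppose $L=d(x_0,t_0)\ge1$. Let $\gamma:[0,L]\to\R^n$ be a minimizing unit speed $g(t_0)$-geodesic from $0$ to $x_0$, and let $f(s)=\min\{s,1\}$. For small $w\in T_{x_0}\R^n$, let $w(s)$ be its parallel extension along $\gamma$. Define $\bar d(\exp_{x_0}w,t)$ to be the $g(t)$-length of the curve $s\mapsto\exp_{\gamma(s)}(f(s)w(s))$. Here $\exp$ and parallel transport refer to $g(t_0)$.

The function $\bar d$ is smooth near $(x_0,t_0)$, and $\bar d\ge d$ with equality at $(x_0,t_0)$. At this point, the variation formulas give $\nabla\bar d=\gamma'(L)$ and
\[
\Delta\bar d=n-1-\int_0^Lf^2\,\Ric(\gamma',\gamma')\,ds.
\]
By \eqref{e-super},
\[
\p_t\bar d=\frac12\int_0^L\p_tg(\gamma',\gamma')\,ds\ge-\int_0^L\Ric(\gamma',\gamma')\,ds+V\bar d-g(V,\gamma')\big|_{s=0}.
\]
Therefore
\[
\Box\bar d\ge-(n-1)-\int_0^1(1-f^2)\Ric(\gamma',\gamma')\,ds-\|V\|(0,t_0)\ge-C,
\]
where $C\ge0$ depends only on the flow on the compact set $\{d\le1\}$.

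Choose a smooth function $\chi$ with $\chi=2$ on $(-\infty,1]$, $\chi(s)\ge s$, $0\le\chi'\le1$ and $|\chi''|\le1$. Put $\psi=\chi(d)+(C+1)(t-t_1)$. Where $d\ge1$, take $\bar\psi=\chi(\bar d)+(C+1)(t-t_1)$. Where $d<1$, take $\bar\psi=\psi$.
\end{proof}

We measure the tilt of a spacelike graph by
\[
v^2=\sum_{i=1}^n|E_i|^2+\sum_{\a=1}^m|\nu_\a|^2,
\]
where $E_i$ and $\nu_\a$ are orthonormal tangent and normal frames. This does not depend on the frames. Every tangent or normal vector $Z$ satisfies $|Z|\le v\|Z\|$. In particular,
\begin{equation}\label{e-elliptic}
v^{-2}\delta_{ij}\le g_{ij}\le\delta_{ij}.
\end{equation}
Summing $Q(Z)=\sum\la Z,E_i\ra^2-\sum\la Z,\nu_\a\ra^2$ over the coordinate vectors $Z$ gives $\sum|E_i|^2-\sum|\nu_\a|^2=n-m$. Hence some unit tangent vector $E$ satisfies
\begin{equation}\label{e-long}
|E|^2\ge\frac{v^2-m}{2n}.
\end{equation}

\begin{lma}\label{l-tilt}
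Let $w:\R^n\to\R^m$ be smooth and spacelike, with $\|A\|\le K$.
\begin{enumerate}
\item[(a)] The graph of $w$ is complete, and $|X(x)-X(0)|\le v(0)\,d\,e^{Kd}$, where $d=d_g(0,x)$.
\item[(b)] $|D^2w|\le C(n)Kv$.
\item[(c)] Suppose that maps $w_j$ as above, with the same $K$, converge locally uniformly to a map whose graph contains no null line. Then their tilts $v_j$ are uniformly bounded on compact sets.
\end{enumerate}
\end{lma}

\begin{proof}
(a) Along a unit speed curve $\gamma$, choose frames which are parallel for the tangent and normal connections. As vectors in $\R^{n,m}$, they satisfy
\[
E_i'=\sum_\a h^\a(\gamma',E_i)\nu_\a,\qquad \nu_\a'=\sum_ih^\a(\gamma',E_i)E_i .
\]
Thus $|(v^2)'|=4\big|\sum h^\a(\gamma',E_i)\,E_i\cdot\nu_\a\big|\le2Kv^2$, and so
\begin{equation}\label{e-logv}
|(\log v)'|\le K.
\end{equation}
A curve of $g$-length $L$ starting at $X(0)$ therefore has Euclidean length at most $v(0)Le^{KL}$. This proves (a).

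(b) Write $A_{ij}=(A_{ij}',A_{ij}'')\in\R^n\times\R^m$. The vector $(0,w_{ij})-A_{ij}$ is tangent, so $w_{ij}=A_{ij}''-Dw(A_{ij}')$. Since $|A_{ij}|\le Kv$, (b) follows.

(c) Suppose that $v_j=v_j(x_j)\to\infty$ with $x_j$ bounded. Let $X_j=(x_j,w_j(x_j))$, and let $E^j$ be a unit tangent vector at $X_j$ satisfying \eqref{e-long}. After passing to a subsequence, $X_j\to X_\infty$ and $E^j/|E^j|\to N$. Here $|N|=1$ and $Q(N)=\lim|E^j|^{-2}=0$.

Let $\gamma_j$ be the geodesic of the $j$-th graph with initial velocity $E^j$, viewed as a curve in $\R^{n,m}$. We have $\gamma_j''=A(\gamma_j',\gamma_j')$, so $|\gamma_j''(s)|\le Kv_je^{K|s|}$ by \eqref{e-logv}. For each fixed $r\in\R$,
\[
\gamma_j\Big(\frac r{|E^j|}\Big)=X_j+r\frac{E^j}{|E^j|}+O\Big(\frac{r^2v_j}{|E^j|^2}\Big)\longrightarrow X_\infty+rN .
\]
So the limit graph contains a null line, which is a contradiction.
\end{proof}

Note that the graph $M$ of a $1$-Lipschitz map satisfies $Q(X-Y)\ge0$ for all $X,Y\in M$. We call a function of $X=(x,y)\in M$ {\it coercive} if it is at least $c|x|-C$ for some constants $c,C>0$.

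\begin{lma}\label{l-null}
Let $M$ be the graph of a $1$-Lipschitz map $w:\R^n\to\R^m$.
\begin{enumerate}
\item[(a)] Let $N\ne0$ be null. If $\la\cdot,N\ra$ is constant on $M$, then $M$ contains the line $(0,w(0))+\R N$. This is the case if, for some $Y$ and $C$, we have $Q(X-Y-rN)\ge-C$ for all $X\in M$ and $r\in\R$.
\item[(b)] If $w$ is admissible, then there is $Y_0\in\R^{n,m}$ such that $Q(X-Y_0)$ is coercive on $M$.
\end{enumerate}
\end{lma}

\begin{proof}
(a) We may assume that $N=(a,b)$ with $|a|=|b|=1$. Then $(w(ra)-w(0))\cdot b=r$ and $|w(ra)-w(0)|\le|r|$. Hence $w(ra)=w(0)+rb$. For the second assertion, the function
\[
r\mapsto Q(X-Y-rN)=Q(X-Y)-2r\la X-Y,N\ra
\]
is bounded below only if $\la X-Y,N\ra=0$.

(b) Let $\mu$ be the image on $M$ of a Gaussian probability measure on $\R^n$, and let $Y_0=\int Y\,d\mu(Y)$. Then $Q(X-Y_0)$ and $\int Q(X-Y)\,d\mu(Y)$ differ by a constant.

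If (b) fails, there are $X_j\in M$ with $|X_j|\to\infty$ such that the nonnegative functions $f_j(Y)=Q(X_j-Y)/|X_j|$ tend to $0$ in $L^1(\mu)$. After passing to a subsequence, $f_j\to0$ almost everywhere, and $X_j/|X_j|\to N$.

Since $f_j(Y)/|X_j|\to Q(N)$, the vector $N$ is null. Since
\[
f_j(Y)-f_j(Y')\to-2\la Y-Y',N\ra,
\]
the function $\la\cdot,N\ra$ is constant almost everywhere on $M$, and hence everywhere. By (a), $M$ contains a null line. This is a contradiction.
\end{proof}

\section{Local maximum principle}\label{s-MP}

Part (a) of the next theorem is an analogue of \cite[Corollary 3.1]{LT}, with the dependence on the exponent $l$ made explicit. Part (b) is a local estimate of the type used in \cite{Chen}.

\begin{thm}\label{t-MP}
Let $u$, $[t_1,t_2]$ and $\psi$ be as in Lemma \ref{l-distance}, and let $R>0$, $\kappa\ge0$. Let $\varphi$ be a smooth function on $\R^n\times[t_1,t_2]$. Assume that, on the set $\{\psi\le R\}$, we have $\varphi\le0$ at $t=t_1$ and
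\[
\Box\varphi\le-\kappa\varphi^2\quad\text{whenever }\varphi>0.
\]
Then the following hold on $\{\psi<R\}$.
\begin{enumerate}
\item[(a)] If $\varphi\le\Lambda$ on $\{\psi\le R\}$ for some $\Lambda>0$, then for every $l\ge1$,
\[
\varphi\le\Lambda\left(\frac{7l\,(t-t_1)}{(R-\psi)^2}\right)^l.
\]
\item[(b)] If $\kappa>0$, then $\varphi\le7\kappa^{-1}(R-\psi)^{-2}$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $l\ge1$ and let $\eta(t)$ be a positive smooth function. Suppose that $(R-\psi)^{2l}\varphi\ge\eta$ somewhere in $\{\psi\le R\}$. This set is compact, so there is a first time $t_0$ and a point $x_0$ at which equality holds. At $(x_0,t_0)$ we have $t_0>t_1$, $\psi<R$ and $\varphi>0$.

Let $\bar\psi$ be given by Lemma \ref{l-distance}, and put $W=\eta\,(R-\bar\psi)^{-2l}$. Then $W\ge\varphi$ near $(x_0,t_0)$ for $t\le t_0$, with equality at $(x_0,t_0)$. Hence, at this point,
\[
-\kappa\varphi^2\ge\Box\varphi\ge\Box W\ge\left(\frac{\eta'}\eta-\frac{2l(2l+1)}{(R-\psi)^2}\right)\varphi .
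\]
Since $(R-\psi)^{-2}=(\varphi/\eta)^{1/l}$ there, we obtain
\begin{equation}\label{e-eta}
\frac{\eta'}\eta+\kappa\varphi\le6l^2\Big(\frac\varphi\eta\Big)^{1/l}.
\end{equation}

For (a), take $\eta=\Lambda\big(7l(t-t_1+\e)\big)^l$ with $\e>0$. The left side of \eqref{e-eta} is at least $l/(t_0-t_1+\e)$, and the right side is at most $\frac67$ of this number. This is impossible, and (a) follows by letting $\e\to0$.

For (b), take $l=1$ and $\eta=7/\kappa$. Then \eqref{e-eta} reads $\kappa\varphi\le\frac67\kappa\varphi$, which is again impossible.
\end{proof}

\begin{cor}\label{c-curvature}
Every complete flow satisfies $\|H\|^2\le n/(2t)$ and $\|A\|^2\le m/(2t)$.
\end{cor}

\begin{proof}
Fix $[t_1,t_2]\subset(0,T)$ and $R>0$, and let
\[
\varphi=\|A\|^2-\frac m{2(t-t_1+\e)}.
\]
If $\e>0$ is small, then $\varphi\le0$ on the compact set $\{\psi\le R,\ t=t_1\}$. By \eqref{e-HA}, $\Box\varphi\le-\frac2m\varphi^2$ whenever $\varphi>0$. So Theorem \ref{t-MP}(b) gives
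\[
\|A\|^2\le\frac m{2(t-t_1)}+\frac{7m}{2(R-\psi)^2}\quad\text{on }\{\psi<R,\ t>t_1\}.
\]
Let $R\to\infty$ and then $t_1\to0$. The proof for $H$ is the same.
\end{proof}

For $Y\in\R^{n,m}$, define
\[
q_t(Y)=\inf_{X\in M_t}Q(X-Y)\in[-\infty,0].
\]
Note that $q_t(Y)=0$ if $Y\in M_t$.

\begin{cor}\label{c-barrier}
Every complete flow satisfies
\[
q_t(Y)\ge q_s(Y)-2n(t-s)
\]
for all $Y\in\R^{n,m}$ and $0<s<t<T$.
\end{cor}

\begin{proof}
We may assume that $q_s(Y)$ is finite. Take $t_1=s$ and $t_2\in(s,T)$, and let
\[
\varphi=q_s(Y)-2n(t-s)-Q(X-Y).
\]
Then $\varphi\le0$ at $t=s$, and $\Box\varphi=0$ by \eqref{e-Q}.

By Corollary \ref{c-curvature}, $\|A\|\le K=\sqrt{m/(2s)}$ on $[s,t_2]$. The functions $v(0,t)$ and $X(0,t)$ are bounded on this interval. So Lemma \ref{l-tilt}(a) gives $\varphi\le Ce^{3KR}$ on $\{\psi\le R\}$, with $C$ independent of $R$. Now apply Theorem \ref{t-MP}(a) with $l=R$. At any fixed point, for $R$ large,
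\[
\varphi\le C\left(\frac{7e^{3K}R\,(t_2-s)}{(R-\psi)^2}\right)^R .
\]
The right side tends to $0$ as $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}(i)]
By Corollary \ref{c-barrier}, for $0<s<t<T$,
\begin{equation}\label{e-two-times}
Q(X-Y)\ge-2n(t-s)\quad\text{for all }X\in M_t,\ Y\in M_s.
\end{equation}
Taking $X$ and $Y$ over the same point of $\R^n$ gives $|u(\cdot,t)-u(\cdot,s)|^2\le2n(t-s)$. Hence $u(\cdot,t)$ converges uniformly to a $1$-Lipschitz map $u_0$, and \eqref{e-two-times} remains true for $s=0$. Together with Corollary \ref{c-curvature}, this proves \eqref{e-est}.

If $M_0$ contained a null line, then so would $M_t$, by \eqref{e-two-times} and Lemma \ref{l-null}(a). This is impossible because $M_t$ is spacelike.
\end{proof}

\section{Comparison principle Theorem \ref{t-comparison}}\label{s-comparison}

From now on, a complete flow is extended continuously to $t=0$. We will use the following elementary fact.

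\smallskip
\noindent$(*)$ {\it Let $f$ be continuous on $\R^n\times[0,\tau]$ and smooth for $t>0$, with $\Box f\ge0$. If $f\to\infty$ as $|x|\to\infty$, uniformly in $t$, then $f\ge\inf f(\cdot,0)$.}
\smallskip

\noindent Indeed, for $\e>0$ the function $f+\e t$ attains its minimum, and it cannot do so at a positive time.

We first extend Corollary \ref{c-barrier} to $s=0$. This needs an argument, since uniform convergence of $u(\cdot,s)$ gives no lower bound for $q_s(Y)$.

\begin{lma}\label{l-time-zero}
Let $u$ be a complete flow on $(0,T)$.
\begin{enumerate}
\item[(a)] $q_t(Y)\ge q_0(Y)-2nt$ for all $Y\in\R^{n,m}$ and $t\in(0,T)$.
\item[(b)] There is a continuous function $\rho$ on $\R^n\times[0,T)$, smooth for $t>0$, with $\Box\rho=0$ and $\rho\ge c|x|$ for some $c>0$.
\end{enumerate}
\end{lma}

\begin{proof}
(a) Suppose first that $Q(X-Y)$ is coercive on $M_0$. After a translation, $Y=0$ and $|x|^2-|u_0|^2\ge c|x|-C$. Thus $|u_0|\le|x|-c/3$ on some large sphere $\{|x|=R\}$. For a small $\tau>0$, we then have $|u|\le|x|-c/4$ on this sphere for all $t\le\tau$. Since $u(\cdot,t)$ is $1$-Lipschitz, the same inequality holds for all $|x|\ge R$. Therefore
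\[
Q(X)\ge\frac c4|x|\quad\text{for }|x|\ge R,\ t\le\tau.
\]
By \eqref{e-Q} and $(*)$, the inequality in (a) holds for $t\le\tau$. By Corollary \ref{c-barrier}, it holds for all $t$.

Now let $Y$ be any point with $q_0(Y)>-\infty$. By Theorem \ref{t-main}(i), $u_0$ is admissible. Let $Y_0$ be given by Lemma \ref{l-null}(b), and put $Y_\e=(1-\e)Y+\e Y_0$ for $0<\e<1$. The identity
\[
Q(X-Y_\e)=(1-\e)Q(X-Y)+\e Q(X-Y_0)-\e(1-\e)Q(Y-Y_0)
\]
shows that $Q(X-Y_\e)$ is coercive on $M_0$, and that $\liminf_{\e\to0}q_0(Y_\e)\ge q_0(Y)$. By the first case,
\[
Q(X-Y_\e)\ge q_0(Y_\e)-2nt\quad\text{for every }X\in M_t.
\]
Letting $\e\to0$ proves (a).

(b) Write $Y_0=(x_0,y_0)$, so that $Q(X-Y_0)\ge c|x|-C$ on $M_0$. For $a\in\R^n$ with $|a|=c/4$, we have
\[
Q\big(X-Y_0-(a,0)\big)=Q(X-Y_0)-2a\cdot(x-x_0)+|a|^2 .
\]
On $M_0$, this is bounded below uniformly in $a$. Apply (a) and then maximize over $a$. This gives
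\[
Q(X-Y_0)+2nt\ge\frac c2|x-x_0|-C'\quad\text{on }\R^n\times[0,T).
\]
By \eqref{e-Q}, we may take $\rho$ to be the left side plus a large constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-comparison}]
We may assume that the infimum at time $0$ is a finite number $-b$. Primes will refer to the second flow.

\textsc{Step 1}: {\it A rough lower bound.} For $Y'\in M_0'$ we have $q_0(Y')\ge-b$. So Lemma \ref{l-time-zero}(a) gives $Q(X-Y')\ge-b-2nt$ for all $X\in M_t$. In other words, $q_0'(X)\ge-b-2nt$. Applying the same lemma to the second flow, we obtain
\begin{equation}\label{e-rough}
F(x,x',t):=Q\big(X(x,t)-X'(x',t)\big)\ge-b-4nt.
\end{equation}

\textsc{Step 2}: {\it A differential inequality.} Fix $(x,x',t)$ with $t>0$, and let $P$, $P'$ be the tangent planes at the two points. Since $P^\perp$ is negative definite, the orthogonal projection $P'\to P$ does not decrease $Q$. Its singular values are therefore at least $1$. So there are orthonormal bases $E_i=dX(e_i)$ of $P$ and $E_i'=dX'(e_i')$ of $P'$ such that $\la E_i,E_i'\ra\ge1$ for each $i$.

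For a function $G(x,x',t)$, define at the given point
\[
\mathcal DG=\p_tG-\sum_{i=1}^n\frac{d^2}{ds^2}\Big|_{s=0}G(x+se_i,\,x'+se_i',\,t).
\]
Since $\sum e_i\otimes e_i=g^{-1}$, the operator $\mathcal D$ agrees with $\Box$ on functions of $(x,t)$. Likewise it agrees with $\Box'$ on functions of $(x',t)$. Using $\Box X=0$ and $\Box'X'=0$, we find
\begin{equation}\label{e-DF}
\mathcal DF=-2\sum_iQ(E_i-E_i')=4\sum_i\big(\la E_i,E_i'\ra-1\big)\ge0.
\end{equation}

\textsc{Step 3}: {\it The maximum principle.} Let $\rho$ and $\rho'$ be given by Lemma \ref{l-time-zero}(b). For $\e>0$ and $\tau<T$, put
\[
G=F+\e\big(\rho(x,t)+\rho'(x',t)+t\big).
\]
By \eqref{e-rough}, $G$ attains its minimum on $\R^n\times\R^n\times[0,\tau]$. At a minimum with $t>0$ we would have $\mathcal DG\le0$, whereas \eqref{e-DF} gives $\mathcal DG\ge\e$. So the minimum is attained at $t=0$, and $G\ge-b$. The theorem follows by letting $\e\to0$.
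\end{proof}

\begin{cor}\label{c-unique}
Two complete flows on $(0,T)$ with the same initial value coincide.
\end{cor}

\begin{proof}
Since $u_0$ is $1$-Lipschitz, the infimum at time $0$ in Theorem \ref{t-comparison} is $0$. Taking $x'=x$ gives $-|u(x,t)-u'(x,t)|^2\ge0$.
\end{proof}

\section{Well-posedness Theorem \ref{t-main}}\label{s-existence}

\subsection{Compactness of complete flows}

We first note that bounds on $v$ and $\|A\|$ give interior bounds on all derivatives of a flow. Indeed, by \eqref{e-elliptic} and Lemma \ref{l-tilt}(b), the equation \eqref{e-flow} is then uniformly parabolic, and $|D^2u|+|\p_tu|$ is bounded. By interpolation, $Du$ is H\"older continuous in space and time. Each component of $u$ therefore solves a linear equation with H\"older coefficients, and the Schauder estimates \cite[Chapter IV]{LSU} can be applied repeatedly.

\begin{prop}\label{p-compact}
Let $u^j$ be complete flows on $(0,\infty)$ whose initial values converge locally uniformly to an admissible map $u_0$. Then a subsequence converges, in the sense of Theorem \ref{t-main}(iii), to a complete flow with initial value $u_0$.
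\end{prop}

\begin{proof}
The maps $u^j$ are $1$-Lipschitz in $x$ and, by \eqref{e-est}, uniformly H\"older continuous in $t$. So a subsequence converges locally uniformly on $\R^n\times[0,\infty)$ to a map $u$ with $u(\cdot,0)=u_0$.

The inequality \eqref{e-two-times} with $s=0$ passes to the limit. If some $M_t$ contained a null line, then by Lemma \ref{l-null}(a) so would $M_0$. Hence no $M_t$ contains a null line.

Apply Lemma \ref{l-tilt}(c) to the maps $u^j(\cdot,t_j)$, for arbitrary sequences $t_j\to t>0$. It shows that the tilts are uniformly bounded on compact subsets of $\R^n\times(0,\infty)$. So the convergence is smooth there, and $u$ is a flow with $\|A\|^2\le m/(2t)$. By Lemma \ref{l-tilt}(a), it is complete.
\end{proof}

\subsection{Proof of Theorem \ref{t-main}}

Part (i) was proved in Section \ref{s-MP}, and the uniqueness in (ii) is Corollary \ref{c-unique}.

\begin{proof}[Proof of existence in (ii)]
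Suppose first that $u_0$ is smooth, spacelike and periodic with respect to a lattice. Then \eqref{e-flow} is a strictly parabolic system on a torus, so it has a smooth spacelike solution on a maximal interval $[0,T)$. A periodic spacelike graph is complete, so \eqref{e-est} holds.

Suppose that $T<\infty$. By \eqref{e-est}, $u(\cdot,t)$ converges uniformly as $t\to T$. The limit is bounded, so its graph contains no null line. By Lemma \ref{l-tilt}(c) and periodicity, $v$ is bounded on $[T/2,T)$. Hence $u$ extends smoothly, as a spacelike map, to $t=T$, and then beyond $T$. This is a contradiction, so $T=\infty$.

Now let $u_0$ be any admissible map. Let $\theta_j:\R\to[-j,j]$ be the $4j$-periodic, $1$-Lipschitz function which equals $s$ on $[-j,j]$ and $2j-s$ on $[j,3j]$. Let $u_0^j$ be the mollification, at scale $1/j$, of
\[
\Big(1-\frac1j\Big)\,u_0\big(\theta_j(x_1),\dots,\theta_j(x_n)\big).
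\]
These maps are smooth, spacelike and periodic, and they converge locally uniformly to $u_0$. Applying Proposition \ref{p-compact} to their flows gives the required solution.
\end{proof}

\begin{proof}[Proof of (iii)]
By Proposition \ref{p-compact}, every subsequence has a convergent subsequence. By Corollary \ref{c-unique}, the limit is always the flow of $u_0$.
\end{proof}

\begin{proof}[Proof of (iv)]
Let $x_j\to x_0\in U$ and $t_j\to0^+$. The maps
\[
u^j(x,t)=t_j^{-1/2}\big(u(x_j+t_j^{1/2}x,\,t_jt)-u_0(x_j)\big)
\]
are complete flows. Their initial values converge to the spacelike linear map $Du_0(x_0)$, whose flow is static. By (iii),
\[
Du(x_j,t_j)=Du^j(0,1)\to Du_0(x_0).
\]
Thus $Du$ is continuous on $U\times[0,\infty)$, and the matrix $g^{ij}$ is continuous and positive definite there.

Let $\zeta$ be a smooth function supported in a ball $B\Subset U$. Then $w=\zeta(u-u_0)$ is continuous on $\overline B\times[0,1]$, it vanishes on the parabolic boundary, and $\Box w$ is bounded. By the solvability of this linear problem in $W^{2,1}_p$ \cite[Chapter IV]{LSU} and the maximum principle, $w\in W^{2,1}_p(B\times(0,1))$ for every $p<\infty$. So $Du$ is locally H\"older continuous up to $t=0$, and the Schauder estimates give (iv).
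\end{proof}

\subsection{Self-expanders and pseudo-hyperbolic space}

\begin{proof}[Proof of Corollary \ref{c-expander}]
If $u$ is the complete flow of $u_0$, then $\lambda^{-1}u(\lambda x,\lambda^2t)$ is the complete flow of $\lambda^{-1}u_0(\lambda x)$. By Theorem \ref{t-main}(i) and (ii), $u$ is a self-expander if and only if $u_0$ is homogeneous. This gives the bijection. The convergence follows from Theorem \ref{t-main}(iii), with $\lambda=\sqrt t$.
\end{proof}

\begin{lma}\label{l-quadric}
Let $M_0$ be the graph of an admissible map, and suppose that $Q\equiv-a$ on $M_0$ for some $a\ge0$. Then $M_0$ has an admissible asymptotic cone $\mathcal C\subset\{Q=0\}$. Moreover, the complete flow from $M_0$ satisfies $Q\equiv-a-2nt$ on $M_t$.
\end{lma}

\begin{proof}
For $Y,Y'\in M_0$, the inequality $Q(Y-Y')\ge0$ gives $\la Y,Y'\ra\le-a\le0$.

Let $y$ and $y'$ be two subsequential limits of $\lambda^{-1}u_0(\lambda x)$ as $\lambda\to\infty$. Then $|y|=|y'|=|x|$ and $|x|^2\le y\cdot y'$. Hence $y=y'$. So the asymptotic cone $\mathcal C$ exists, it lies in $\{Q=0\}$, and
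\begin{equation}\label{e-cone}
\la Y,Z\ra\le0\quad\text{for all }Y\in M_0,\ Z\in\mathcal C.
\end{equation}

Suppose that $\mathcal C$ contains a null line with direction $N$. By Lemma \ref{l-null}(a), it then contains $\R N$. So $\la\cdot,N\ra=0$ on $M_0$ by \eqref{e-cone}, and $M_0$ contains a null line. This contradiction shows that $\mathcal C$ is admissible.

Let $f=Q(X)+a+2nt$. Lemma \ref{l-time-zero}(a) with $Y=0$ gives $f\ge0$. For the upper bound, \eqref{e-cone} gives $q_0(Z)\ge-a$ for $Z\in\mathcal C$. Hence
\[
Q(X)-2\la X,Z\ra\ge-a-2nt\quad\text{for all }X\in M_t,\ Z\in\mathcal C.
\]
Since $\mathcal C$ is a cone, this forces $\la X,Z\ra\le0$. Choosing $Z$ over the same point $x$ as $X$, we get $|x|^2\le|u||x|$, and so $Q(X)\le0$. Thus $0\le f\le a+2nt$.

Finally, $\Box f=0$, and $f=0$ at $t=0$. Apply $(*)$ to $\e\rho-f$, where $\rho$ is given by Lemma \ref{l-time-zero}(b), and let $\e\to0$. This gives $f\equiv0$.
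\end{proof}

\begin{proof}[Proof of Corollary \ref{c-hyperbolic}]
Let $\Sigma\subset\HH^{n,m-1}$ be a spacelike $n$-submanifold, with position vector $\hat X$ and with mean curvature vector $\hat H$ in $\HH^{n,m-1}$. Its mean curvature vector in $\R^{n,m}$ is $\hat H+n\hat X$. Put $r=\sqrt{a+2nt}$ and $d\tau=r^{-2}dt$. It follows that $M_t=r\Sigma_\tau$ moves by mean curvature in $\R^{n,m}$ if and only if $\Sigma_\tau$ moves by mean curvature in $\HH^{n,m-1}$.

(a) Let $\mathcal C\subset\{Q=0\}$ be an admissible cone. By Corollary \ref{c-expander} and Lemma \ref{l-quadric} with $a=0$, its flow is $\sqrt{2nt}\,\Sigma$ for a fixed complete $\Sigma\subset\HH^{n,m-1}$. The corresponding flow in $\HH^{n,m-1}$ is static, so $\Sigma$ is maximal. Letting $t\to0$ shows that its asymptotic cone is $\mathcal C$.

Conversely, let $\Sigma'$ be connected, complete and maximal, with asymptotic cone $\mathcal C$. Then $\sqrt{2nt}\,\Sigma'$ is a complete flow with initial value $\mathcal C$. So $\Sigma'=\Sigma$ by Corollary \ref{c-unique}.

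(b) Take $a=1$ and $\tau=\frac1{2n}\log(1+2nt)$. Existence and uniqueness follow from Theorem \ref{t-main}(ii), Lemma \ref{l-quadric} and the correspondence above. The same lemma shows that the asymptotic cone $\mathcal C$ of $M_0$ exists and is admissible. By Corollary \ref{c-expander}, $\Sigma_\tau=(1+2nt)^{-1/2}M_t$ converges locally smoothly to the time $1/(2n)$ slice of the flow of $\mathcal C$. This slice is the maximal submanifold $\Sigma$ of part (a).
\end{proof}

\end{document}
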